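\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bk}{\mathbf k}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Algebraic Billiards: the Generic Dynamical Degree and the Ivrii Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

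\begin{abstract}
We settle two questions about billiards in algebraic plane curves. First, we compute the dynamical degree of the billiard in the generic curve of degree $d$, in every characteristic other than $2$. It is the cubic algebraic integer conjectured by Weinreich. Second, we prove the Ivrii Conjecture for every plane domain with piecewise algebraic boundary: its periodic orbits have measure $0$. No convexity, smoothness or genericity is assumed. Both proofs work by showing that the field generated by a trajectory grows as much as possible at each bounce.
\end{abstract}

\maketitle

\section{Introduction}

A billiard ball in a plane domain travels along straight lines and leaves the boundary at the angle at which it arrived. When the boundary lies on an algebraic curve $C$ of degree $d\geq2$, this rule makes sense over any algebraically closed field $\bk$ of characteristic not $2$, at the price of becoming multivalued \cite{G1,W1}. Let $D$ be the conic of unit vectors for a nondegenerate quadratic form. The \emph{secant correspondence} $s$ moves $(x,v)\in C\times D$ to the $d-1$ pairs $(x',v)$, where $x'$ is another point of $C$ on the line through $x$ with direction $v$. The \emph{reflection} $r$ keeps $x$ and reflects $v$ in the tangent line at $x$. The \emph{billiards correspondence} is
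\[ b=r\circ s: C\times D\vdash C\times D. \]

In \cite{W2}, Weinreich used a special table, the Fermat hyperbola, to bound the degree growth of the generic billiard from below and to show that its periodic orbits have measure $0$. We replace the bound by the exact value, and we remove the word ``generic'' from the second result.

\subsection{Dynamical degrees}

The first dynamical degree of a dominant correspondence $f$ of a smooth projective surface is $\lambda_1(f)=\lim((f^n)_*H\cdot H)^{1/n}$, where $H$ is any ample class. It is a birational invariant \cite{Tr}. Let $\rho_d$ be the largest root of
\[ \Phi_d(t)=t^3-(2d^2-d-3)t^2+(2d^2-4d+3)t-(d-1). \]
For the generic curve of degree $d$, the bounds known so far are
\[ \frac{2d^2-3d+\sqrt{(2d^2-3d)^2-4(d-1)}}{2}\ \leq\ \lambda_1(b)\ \leq\ \rho_d . \]
The upper bound is from \cite{W1}. The lower bound is the main theorem of \cite{W2}, and requires $2d\neq0$ in $\bk$. The two differ by roughly $2d$; for cubics they are $8.77\ldots$ and $11.21\ldots$. Both papers conjecture that the upper bound is the truth. More precisely, \cite{W1} conjectures that $b$ becomes algebraically stable on the \emph{modified phase space} $P$, the blowup of $C\times D$ at the indeterminacy points of $s$ and $r$. We prove this.

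\begin{thm}\label{thm_dd}
Let $\bk$ be algebraically closed of characteristic not $2$, and let $C$ be the generic plane curve of degree $d\geq2$ over $\bk$. Then the lift of $b$ to $P$ is algebraically stable, and
\[ \lambda_1(b)=\rho_d. \]
The same holds for all curves outside a countable union of proper subvarieties of the space of curves of degree $d$.
\end{thm}

\subsection{Periodic orbits}

The Ivrii Conjecture asserts that the periodic points of a Euclidean billiard have measure $0$. For smooth boundaries, this property implies Weyl's two-term asymptotic formula for the eigenvalues of the Laplacian \cite{Iv}. In the plane it is known for periods $3$ and $4$ \cite{Ry,GK}, for convex analytic and for concave piecewise analytic boundaries \cite{Va,SV}, and for $\mc C^\infty$-generic boundaries \cite{PS}.

Two earlier results concern algebraic boundaries and unbounded periods. Glutsyuk \cite{G2} treated odd periods, for piecewise algebraic boundaries whose complexifications miss the two circular points at infinity. Weinreich \cite{W2} treated all periods, for a single curve with algebraically independent coefficients. He deduced this from the fact that the generic complex billiard is not \emph{$n$-reflective}, meaning that the graph of $b^n$ does not contain the diagonal.

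\begin{thm}\label{thm_ivrii}
\leavevmode
\begin{enumerate}
\item Let $C\subset\PP^2_\C$ be any irreducible curve of degree $d\geq2$, possibly singular. For all $n\geq1$, the graph of $b^n$ is irreducible and $b$ is not $n$-reflective.
\item Let $\Omega\subset\R^2$ be any bounded semialgebraic open set. Then the periodic points of the classical billiard map in $\Omega$ have measure $0$.
\end{enumerate}
\end{thm}

In (2), as usual, orbits that hit a singular point of $\partial\Omega$ or are tangent to $\partial\Omega$ are discarded. It follows that the Weyl conjecture holds for every bounded semialgebraic plane domain with smooth boundary. Part (1) is the algebraic case of Conjecture B in \cite[Section 6]{G3}.

\subsection{Sketch of the proofs}

The obstruction to algebraic stability on $P$ is a chain of isotropic chords of $C$ that begins and ends with a tangent line. There are exponentially many chains to exclude. We show that all chains of a given length and type are Galois conjugate, by exhibiting one chain along which every step is an Eisenstein equation. It comes from degenerating $C$ to a curve with an inscribed square, each of whose sides has contact of order $d-1$ at one end. The use of a degeneration, and of a one-dimensional subsystem, follows the pattern of \cite{W2}.

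For Theorem \ref{thm_ivrii}, we follow a generic line through a sequence of algebraic mirrors. Straight mirrors can be unfolded, and reflections in confocal conics commute. We prove that once these two phenomena and backtracking are accounted for, the Galois group of each reflection over the whole past of the trajectory is as large as possible (Theorem \ref{thm_galois}). A trajectory therefore cannot close up. If some Galois group were too small, two discriminants would agree modulo squares. We descend such a relation to a single mirror. For a mirror of degree at least $3$ it produces a polynomial first integral, contradicting the solution of the Polynomial Birkhoff Conjecture by Bialy--Mironov and Glutsyuk \cite{BM,G4}. For conics we use heights and valuations.

\subsection{Related questions}

Controlling a tower of algebraic functions through Eisenstein polynomials and discriminants is a familiar method for iterated polynomials \cite{Od}. It is also in the spirit of Cohen's proof that translations and power maps generate a free product \cite{Co}. Isotropic chains were used to study periodic orbits by Glutsyuk \cite{G2}. Straight mirrors and confocal conics are exactly the sources of examples in his classification of $4$-reflective complex billiards \cite{G1,G3}.

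Our arguments use algebraicity throughout. They do not settle the Ivrii Conjecture for analytic or smooth boundaries.

\subsection*{Outline}
Section \ref{sect_prelim} fixes notation. Section \ref{sect_dd} proves Theorem \ref{thm_dd}, and is independent of the later sections. Sections \ref{sect_high} and \ref{sect_conics} treat mirrors of degree at least $3$ and conics, respectively. Section \ref{sect_galois} computes the Galois groups of trajectories, and Section \ref{sect_periodic} proves Theorem \ref{thm_ivrii}.

\section{Preliminaries}\label{sect_prelim}

\subsection{Billiards and stability}

All nondegenerate quadratic forms over $\bk$ are equivalent, so we may use coordinates $(z,w)$ in which the form is $dz\,dw$. Unit vectors are then $(1/y,y)$, and $y$ identifies $D$ with $\PP^1$. The \emph{isotropic} directions are $y=0$ (horizontal) and $y=\infty$ (vertical). The corresponding points at infinity are the \emph{circular points}. Reflection is
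\begin{equation}\label{eq_r}
r(x,y)=(x,\ m(x)/y),\qquad m=dw/dz|_C .
\end{equation}

For a surface correspondence $f$, we write $\Ind f$ for the set of points with infinite image and $\Exc f$ for the set of points with infinite preimage. It is \emph{algebraically stable} if $(f^n)_*=(f_*)^n$ on $\Num$ for all $n$. We use the following standard criterion.

\begin{lemma}[{\cite[Section 2.4]{W2}}]\label{lem_as}
If $f^n(\Exc f)\cap\Ind f=\varnothing$ for all $n\geq0$, then $f$ is algebraically stable, and $\lambda_1(f)$ is the spectral radius of $f_*$.
\end{lemma}

\subsection{Lines and square classes}\label{sect_lines}

This subsection is over $\C$, and is used from Section \ref{sect_high} on. In Euclidean coordinates, an oriented non-isotropic line is given by its direction $v=(v_1,v_2)=(\cos\theta,\sin\theta)$ and its moment $p=x\times v$, where $x$ is any of its points. With $y=e^{i\theta}$, these lines form a surface $\mc L\cong\Gm\times\A^1$. The coordinates $[v_1:v_2:p]$ map $\mc L$ two-to-one to the dual plane.

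We write $a\equiv a'$ \emph{in} a field $K$ if $aa'$ is a nonzero square in $K$. The \emph{support} $\supp g$ of $g\in\C(\mc L)^*$ is the union of the curves in $\mc L$ along which $g$ has odd order.

Let $C$ be irreducible of degree $d\geq2$, and let $\pi:C\times D\dashrightarrow\mc L$ send $(x,v)$ to the line through $x$ with direction $v$. The points of $C$ on a generic unoriented line have Galois group $S_d$, and inertia along the dual curve is a transposition \cite[III.1]{ACGH}. Passing to $\C(\mc L)$ gives a subgroup of index at most $2$ that contains a transposition, so the group is still $S_d$. Let $\delta_C\in\C(\mc L)^*$ be the discriminant of this extension. Then $\supp\delta_C$ consists of the tangent lines of $C$ and possibly some pencils through singular points of $C$.

Given a generic line $\ell_0$ and its successive reflections $\ell_1,\ell_2,\ldots$ at points $x_1,x_2,\ldots$, we write
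\[ F_j=\C(\ell_j),\qquad E_j=F_{j-1}(x_j)=F_j(x_j). \]
All these fields lie in one algebraic closure of $F_0$, and every $\ell_j$ is again generic.

\section{The dynamical degree}\label{sect_dd}

Let $f(z,w)$ be the polynomial of degree $d$ with indeterminate coefficients, let $K$ be the field that they generate over $\bk$, and let $C=\{f=0\}$. The curve $C$ is smooth, is transverse to the line at infinity, and misses the circular points. A dimension count shows that each isotropic tangent line has exactly one point of tangency, with contact of order $2$.

\subsection{Isotropic chains}

Assume $d\geq3$. A \emph{chain} consists of points $x_n=(z_n,w_n)\in C$ and lines $L_n\ni x_n$, for $n\geq0$, as follows. The lines are alternately horizontal and vertical. The line $L_0$ is tangent to $C$ at $x_0$, and $x_1\neq x_0$ is another point of $L_0\cap C$. For $n\geq1$, the point $x_{n+1}\in L_n$ is a root of the polynomial $q_n$ of degree $d-1$ obtained by dividing $f|_{L_n}$ by its linear factor at $x_n$. Put $K_n=K(x_0,\ldots,x_n)$.

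\begin{prop}\label{prop_chain}
For every chain and every $n\geq1$, the polynomial $q_n$ is irreducible over $K_n$, and $L_n$ is not tangent to $C$.
\end{prop}

\begin{proof}
The second claim follows from the first. Indeed, if $q_n$ is irreducible then $x_n$ is not a root of it, and all its roots have the same multiplicity, which is $1$ or a power of the characteristic. This multiplicity is at most $2$, so it is $1$.

By symmetry, let $L_0$ be horizontal. Consider the tuples $(f,z_0,z_1,w_0)$ with $f$ any polynomial of degree at most $d$, such that $z_0\neq z_1$ and
\[ (z-z_0)^2(z-z_1)\ \text{ divides }\ f(z,w_0). \]
These are three independent linear conditions on $f$. So the tuples form a vector bundle $Y_1$ over an open subset of $\A^3$, of the same dimension as the space of polynomials. The start of any chain is a generic point of $Y_1$. Hence all pairs $(x_0,x_1)$ are conjugate over $K$. By induction on $n$, it is now enough to find \emph{one} chain for which every $q_n$ is irreducible.

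Let $Y_2\subset Y_1\times\A^1$ be defined by $q_1(w_2)=0$. This is a fourth linear condition on $f$. It is independent of the first three everywhere, since $w-w_0$ satisfies them and has $q_1=1$. Thus $Y_2$ is a vector bundle over an open subset of $\A^4$. In particular it is smooth and irreducible, so $q_1$ is irreducible and $K_2=\bk(Y_2)$.

Now set
\[ f_0=z(z-1)\left[(1-w)z^{d-2}+w(z-1)^{d-2}\right]+w(w-1)\left[(1-z)(w-1)^{d-2}+zw^{d-2}\right]. \]
Each bracket has degree at most $d-2$, and
\begin{align*}
f_0(0,w)&=w(w-1)^{d-1}, & f_0(z,1)&=z(z-1)^{d-1},\\
f_0(1,w)&=w^{d-1}(w-1), & f_0(z,0)&=z^{d-1}(z-1).
\end{align*}
Let $V_0,V_1,V_2,V_3$ be the points $(0,0),(0,1),(1,1),(1,0)$, with indices modulo $4$. On the line $V_iV_{i+1}$, the polynomial $f_0$ has a simple zero at $V_i$ and a zero of order $d-1$ at $V_{i+1}$.

The tuple $(f,z_0,z_1,w_0,w_2)=(f_0,0,1,0,0)$ is a point of $Y_2$. Let $\nu$ be the discrete valuation of $K_2$ given by order of vanishing at this point. Then $\nu(w_2-w_0)=1$, and the coefficients of $f-f_0$ have valuation at least $1$. The polynomial $q_2(z)=f(z,w_2)/(z-z_1)$ reduces to $z^{d-1}$. Since $f(z_0,w_0)=0$ and $\partial_wf_0(0,0)\neq0$, we have $\nu(q_2(z_0))=\nu(w_2-w_0)=1$. So $q_2$ is Eisenstein in $z-z_0$.

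Put $\epsilon_n=(d-1)^{2-n}$. We claim that for all $n\geq3$:
\begin{itemize}
\item $\nu$ extends to $K_n$ with value group $\epsilon_n\Z$, and $x_n$ reduces to $V_{n-3}$;
\item the coordinate that is constant on $L_n$ differs from its value on the line $V_{n-3}V_{n-2}$ by an element of valuation $\epsilon_n$.
\end{itemize}
This holds for $n=3$, because $\nu(z_3-z_0)=\epsilon_3<1\leq\nu(z_0)$. Suppose it holds for $n$. Then $q_n$ reduces to a polynomial with a root of order $d-1$ at $V_{n-2}$. Let $a$ be the point where $L_n$ crosses the line $V_{n-2}V_{n-1}$. On that line $f_0$ has a simple zero at $V_{n-2}$, so $\nu(f_0(a))=\epsilon_n$. As $\epsilon_n<1$, we also get $\nu(q_n(a))=\nu(f(a))=\epsilon_n$. Thus $q_n$ is Eisenstein in the coordinate on $L_n$ centered at $a$. This proves that $q_n$ is irreducible, and gives the claim for $n+1$.
\end{proof}

\subsection{Algebraic stability}

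Let $\hat s,\hat r,\hat b$ be the lifts of $s,r,b$ to $P$. Their local structure is due to Weinreich \cite{W1}; we recall what is needed.

The set $\Ind r$ consists of the pairs $(x,v)$ with $v$ isotropic and tangent to $C$ at $x$. The set $\Ind s$ consists of the pairs $(x,v)$ with $x$ at infinity in the direction $v$. The zeros and poles of $m$ are simple. So by \eqref{eq_r}, $r$ is an elementary transformation over each of them, which one blowup resolves. It fixes the points of $\Ind s$. Hence $\hat r$ is an automorphism.

The blowup of $C\times D$ at $\Ind s$ is the variety of triples $(x,v,L)$, where $L$ is a projective line through $x$ and through the point at infinity of $v$. It is finite over the surface of pairs $(v,L)$, and $s$ exchanges the points in each fiber. So $s$ has no indeterminacy there. At a point $(x,v)\in\Ind r$, one branch of $s$ is a local involution fixing $(x,v)$, and this branch lifts to the blowup. The other images of $(x,v)$ are the pairs $(x',v)$, where $x'\neq x$ lies on $C$ and on the tangent line at $x$. Let $R$ be the set of all these pairs. Then
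\[ \Ind\hat b=\Ind\hat s=\Exc\hat s\subset R,\qquad \Exc\hat b\subset\hat r(R). \]

\begin{proof}[Proof of Theorem \ref{thm_dd}]
If $d=2$, then $R$ is empty. Let $d\geq3$, and write $v_n$ for the direction of the line $L_n$ in a chain. The points of $R$ have the form $(x_1,v_0)$. By Proposition \ref{prop_chain}, no $L_n$ with $n\geq1$ is tangent to $C$. So $\hat r(x_n,v_{n-1})=(x_n,v_n)$, this point is neither in $R$ nor on an exceptional curve, and its images under $\hat s$ are the points $(x_{n+1},v_n)$. By induction, the forward orbit of $\Exc\hat b$ consists of points $(x_n,v_n)$ with $n\geq1$, and it misses $\Ind\hat b$.

By Lemma \ref{lem_as}, $\hat b$ is algebraically stable and $\lambda_1(b)$ is the spectral radius of $\hat b_*$ on $\Num P$. That spectral radius is $\rho_d$, as computed in \cite[Section 7]{W1}. Finally, the curves having a chain with $L_n$ tangent form, for each $n$, a constructible set that misses the generic point. This gives the last assertion.
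\end{proof}

\begin{remark}
The value $\rho_d$ can be checked as follows. Let $C_0,D_0$ be the classes of $C\times\mathrm{pt}$ and $\mathrm{pt}\times D$. Let $\mc E_s,\mc E_r$ be the sums of the exceptional curves over $\Ind s$ and $\Ind r$. Then $\hat s_*$ and $\hat r_*$ send $(C_0,D_0,\mc E_s,\mc E_r)$ to
\begin{gather*}
\big((d-1)C_0,\ \ 2C_0+(d-1)D_0-\mc E_s,\ \ 2dC_0-\mc E_s,\ \ \mc E_r\big),\\
\big(C_0+d(d-1)D_0-\mc E_r,\ \ D_0,\ \ \mc E_s,\ \ 2d(d-1)D_0-\mc E_r\big),
\end{gather*}
respectively. The span of these four classes contains an ample class, and on it $\hat r_*\hat s_*$ has characteristic polynomial $(t-d+1)\Phi_d(t)$.
\end{remark}

\section{Mirrors of degree at least 3}\label{sect_high}

From now on we work over $\C$. In this section, $C$ is an irreducible curve of degree $d\geq3$.

\subsection{Invariant curves}

The main external input is the following theorem, stated here in dual form.

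\begin{thm}[{Glutsyuk \cite[Theorem 1.25]{G4}, building on \cite{BM}}]\label{thm_glu}
Let $C'\subset\PP^2_\C$ be an irreducible curve other than a line. Let $\Psi(v_1,v_2,p)$ be a homogeneous polynomial of degree $2k$ such that $\Psi/(v_1^2+v_2^2)^k$ is nonconstant. Suppose that for general $x\in C'$, the function $v\mapsto\Psi(v,x\times v)$ is invariant under reflection in the tangent line at $x$. Then $C'$ is a conic.
\end{thm}

An \emph{edge} is an irreducible curve $e\subset C\times D$ that dominates $C$, and at whose general point $(x,v)$ the direction $v$ is neither isotropic nor tangent to $C$. The involution $r$ permutes the edges. The map $\pi$ is \'etale at the general point of an edge, and we write $\pi(e)$ for the image curve. Thus $g\circ\pi$ has odd order along $e$ if and only if $\pi(e)\subset\supp g$. A finite union $\mc S$ of curves in $\mc L$ is \emph{invariant} if, for all edges $e$,
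\[ \pi(e)\subset\mc S\implies\pi(re)\subset\mc S. \]

\begin{lemma}\label{lem_invt}
Every invariant $\mc S$ is empty.
\end{lemma}

\begin{proof}
Suppose not. Reversal of orientation commutes with $r$, so we may assume it preserves $\mc S$. Let $\Psi$ be a reduced homogeneous equation for the image of $\mc S$ in the dual plane. It is nonconstant and prime to $v_1^2+v_2^2$. For general $x\in C$, the roots of the binary form $\Psi(v,x\times v)$ are non-isotropic. By biduality they are simple, except possibly for the tangent direction. Reflection fixes the tangent direction, and by invariance it permutes the other roots. Being a linear involution, it multiplies the form by $\pm1$. Now Theorem \ref{thm_glu} applied to $\Psi^2$ contradicts $d\geq3$.
\end{proof}

\begin{lemma}[runs of reflections]\label{lem_run}
Let $\ell_0,\ldots,\ell_k$, $k\geq1$, be the successive reflections of a generic line at points $x_1,\ldots,x_k\in C$, with $x_{j+1}\neq x_j$. Let $g,g'\in\C(\mc L)^*$ and $u_j\in E_j^*$ satisfy
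\[ g'(\ell_0)\equiv u_1\text{ in }E_1,\qquad u_j\equiv u_{j+1}\text{ in }E_jE_{j+1},\qquad u_k\equiv g(\ell_k)\text{ in }E_k. \]
Then $\supp g=\supp g'=\varnothing$.
\end{lemma}

\begin{proof}
We can regard $u_j$ as a function on $C\times D$ in two ways, through $(x_j,\ell_j)$ or through $(x_j,\ell_{j-1})$. They differ by $r$. Let $\mc D$ be the finite set of edges along which some $u_j$ has odd order, in either sense. It is stable under $r$.

We claim that if $e\in\mc D$ and $e'\neq e$ is an edge with $\pi(e')=\pi(e)$, then $e'\in\mc D$. By symmetry, say $u_j$ is odd along $e$ as a function of $(x_j,\ell_j)$. If $j=k$, then $\pi(e)\subset\supp g$, so $u_k$ is odd along $e'$. Let $j<k$. The variety of triples $(\ell,x,x')$ with $x\neq x'$ in $\ell\cap C$ is irreducible, with function field $E_jE_{j+1}$. It contains a curve lying over both $e$ and $e'$, along which both projections to $C\times D$ are generically \'etale. So $u_{j+1}$ is odd along $e'$, proving the claim.

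It follows that $\supp g\cup\supp g'\cup\bigcup_{e\in\mc D}\pi(e)$ is invariant. Apply Lemma \ref{lem_invt}.
\end{proof}

\subsection{Cubics}

Two consecutive reflections in a cubic need separate treatment, since the second is only a quadratic extension. In this subsection $d=3$. For $g\in\C(\mc L)^*$, define $g^\sharp\in\C(\mc L)^*$ by letting $g^\sharp(\ell)$ be the product of the values of $g$ on the three reflections of $\ell$.

\begin{lemma}\label{lem_flex}
If $\supp g=\supp\delta_C$, then $\supp g^\sharp\neq\varnothing$.
\end{lemma}

\begin{proof}
Every irreducible cubic has a flex $o$ at a smooth point. Choose a projective chart centered at $o$ in which $C$ is $\eta=\xi^3+O(\xi^4)$. Parametrize the lines through $x=(\xi,\eta)\in C$ by writing their slopes as $u\xi^2$, and let $\xi\to0$.

Suppose $u\to u_0\in\C$. Then the line tends to the flex tangent, so it misses any singular point of $C$. Its other two points on $C$ have abscissas $(\alpha+o(1))\xi$, where $\alpha^2+\alpha+1=u_0$. If $\alpha\neq0$, the parameter of the same line at such a point tends to $u_0/\alpha^2$. The line can be tangent to $C$ only if $u_0=3$ (tangency at $x$) or $u_0=3/4$ (tangency elsewhere), and both kinds of tangent occur.

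The parameter of the line from $x$ to a circular point tends to $\infty$ if that point is off the flex tangent, to $1$ if it is $o$, and to $0$ otherwise. Call the two limits $u_I,u_J$; they are not both $1$. Reflection at $x$ exchanges these two lines and fixes the tangent. So it converges to the involution $\iota$ given by
\[ \frac1{u-3}+\frac1{\iota(u)-3}=\frac1{u_I-3}+\frac1{u_J-3}. \]
Let $\ell$ be the reflection at $x$ of the line through $x$ that is tangent elsewhere. Its parameter tends to
\[ u_0=\iota(3/4)\in\{21/4,\ 12,\ -3/2,\ -15,\ 3/7\}. \]
In each case $4u_0-3$ is not a square in $\Q$. So $\alpha$ is irrational, and hence so are $\alpha^2=u_0-1-\alpha$ and $\iota(u_0/\alpha^2)$. In particular $\iota(u_0/\alpha^2)\notin\{3,3/4,\infty\}$. Thus $\ell$ meets $C$ at three distinct moving points, and exactly one of its three reflections lies in $\supp\delta_C$. So $g^\sharp$ has odd order along the curve traced by $\ell$.
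\end{proof}

\begin{lemma}\label{lem_cubic}
Let $\ell_0,\ell_1,\ell_2$ be the successive reflections of a generic line at distinct points $x_1,x_2\in C$. Let $g,g'\in\C(\mc L)^*$ have the same support $\mc S$, and suppose $g'(\ell_0)$ is not a square in $E_1E_2$. Put $B=F_0(\sqrt{g'(\ell_0)})$. If $g(\ell_2)\equiv f$ in $BE_1E_2$ for some $f\in B$, then $\mc S=\varnothing$.
\end{lemma}

\begin{proof}
The double cover of $\mc L$ with function field $B$ is unramified over curves not in $\mc S$. Let $\mc S_0$ be the union of the curves not in $\mc S$ above which $f$ has odd order along some divisor.

Let $e\neq e'$ be edges with $\pi(e)=\pi(e')$ and $\pi(re)\not\subset\mc S$. The variety of tuples $(\ell_1,x_1,x_2,\sqrt{g'(\ell_0)})$ is irreducible. Each divisor of $B$ over $\pi(re)$ lifts to a divisor of this variety that lies over $e$ and $e'$, and all the projections are generically \'etale along it. Comparing orders gives
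\[ \pi(re)\subset\mc S_0\iff\pi(re')\subset\mc S. \]
Consequently, for any edges $e,e'$ with $\pi(e)=\pi(e')$, if $\pi(re)\subset\mc S\cup\mc S_0$ then $\pi(re')\subset\mc S\cup\mc S_0$. Indeed, if $\pi(re)\subset\mc S_0$ this is the forward implication. If $\pi(re)\subset\mc S$ and $\pi(re')\not\subset\mc S$, it is the backward implication with $e$ and $e'$ exchanged.

Let $\mc S_1$ be the union of the curves $\pi(re)$ for which $\pi(e)\subset\mc S\cup\mc S_0$. We have shown that $\mc S\cup\mc S_0\cup\mc S_1$ is invariant. Apply Lemma \ref{lem_invt}.
\end{proof}

\section{Confocal conics}\label{sect_conics}

All conics in this section are nondegenerate and real. Fix a confocal family. After a real isometry, its members $C_\mu$ are the envelopes of the lines with $\lambda=\mu$, where
\[ \lambda=p^2-c^2\sin^2\theta\quad(c>0),\qquad\lambda=p^2,\qquad\text{or}\qquad\lambda=p\sin\theta . \]
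These are the cases of central conics with distinct foci, circles, and parabolas. We have $\delta_{C_\mu}\equiv\lambda-\mu$.

Let $\K=\overline{\C(\lambda)}$. We define a curve $A$ over $\K$ that parametrizes lines with the given value of $\lambda$. In the first case, $A$ is the complete genus one curve $p^2=\lambda+c^2\sin^2\theta$. For circles, we fix $p=\sqrt\lambda$ and take $A=\Gm$ with coordinate $y$. For parabolas, $A=\Gm$ with coordinate $\tau=\tan(\theta/2)$.

The following is the classical description of billiards in confocal conics \cite[Chapter 4]{Ta}, \cite{DR}. The two reflections of a line in $C_\mu$ preserve $\lambda$ and are defined over $\C(\mc L)(\sqrt{\lambda-\mu})$. They act on $A$ as mutually inverse translations $T_\mu^{\pm1}$, exchanged by changing the sign of the square root. In particular, the $T_\mu$ commute. For circles and parabolas, $T_\mu$ multiplies the coordinate by a number $\kappa$, where
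\begin{equation}\label{eq_kappa}
\kappa+\kappa^{-1}=4\lambda/\mu-2\quad\text{(circles)},\qquad \kappa+\kappa^{-1}=4\mu/\lambda-2\quad\text{(parabolas)}.
\end{equation}

\begin{lemma}\label{lem_conic}
The translation $T_\mu$ has infinite order. Let $\ell_0\in A(\K)$, $\ell_i=T_\mu^i\ell_0$, and $j\geq1$. Then $\ell_{-j}$ and $\ell_j$ cannot be non-isotropic lines tangent to conics $Q_-$ and $Q_+$ outside the family.
\end{lemma}

\begin{proof}
Suppose they are. Since $\lambda$ is transcendental, $\ell_{\pm j}$ is then a generic tangent line of $Q_\pm$.

\emph{Central conics.} Let $\hgt$ be the Weil height over $\K$, normalized by $\hgt(\lambda)=1$. The line $\ell_i$ joins points $t_i,t_{i+1}$ of $C_\mu\cong\PP^1$. The dual plane is the symmetric square of $C_\mu$, so $\hgt(\ell_i)=\hgt(t_i)+\hgt(t_{i+1})$. The points $t_{i\pm1}$ are the roots of a binary quadratic form whose coefficients have bidegree $(2,1)$ in $(t_i,\lambda)$. These coefficients have no common zero on $\PP^1\times\PP^1$: a common zero would be a point of $C_\mu$ that is a real or imaginary focus, or a circular point. Therefore $\hgt(t_{i-1})+\hgt(t_{i+1})=2\hgt(t_i)+1$, and
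\begin{equation}\label{eq_height}
\hgt(\ell_{-j})+\hgt(\ell_j)=2\hgt(\ell_0)+2j^2 .
\end{equation}
This identity holds for all $\ell_0$ and $j$, so $T_\mu$ has infinite order.

The pencil $\lambda$ has four simple base points, the isotropic lines through the real foci. If $\beta$ of them are tangent to $Q_\pm$, then $\lambda$ has degree $4-\beta$ on the dual of $Q_\pm$, so $\hgt(\ell_{\pm j})=2/(4-\beta)$. As $Q_\pm$ is real and outside the family, $\beta\leq2$. So the left side of \eqref{eq_height} is at most $2$, forcing $j=1$ and $\hgt(\ell_0)=0$. Then $t_1$ is constant and $\ell_1$ passes through a fixed point, a contradiction.

\emph{Circles.} Here and in the next case, $T_\mu$ has infinite order because $\kappa$ is nonconstant. Let $\nu$ be a valuation of $\K/\C$ with $\nu(p)<0$. By \eqref{eq_kappa}, $|\nu(y_j/y_{-j})|=4j|\nu(p)|$. So one of $y=y_{\pm j}$ has $|\nu(y)|>|\nu(p)|$; by symmetry say $\nu(y)>0$. The dual conic is defined by a quadratic form in $(y^{-1},y,p)$. The monomials $y^{-2},py^{-1},p^2$ have poles of distinct orders at $\nu$, and the other three monomials have none. So these three do not occur, and the form is degenerate, a contradiction.

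\emph{Parabolas.} By \eqref{eq_kappa}, $\kappa$ is a unit except at the zeros of $\lambda$, where $|\nu(\kappa)|=\nu(\lambda)$. Consider a generic tangent line to a conic $Q$, and a valuation with $\nu(\tau)\neq0$. Then $\nu(\sin\theta)=|\nu(\tau)|$. If $Q$ is a parabola with axis parallel to that of the family, then $\nu(\lambda)=0$. For any other $Q$ the moment $p$ stays finite, so $\nu(\lambda)\geq|\nu(\tau)|$.

Thus $|\nu(\tau_{\pm j})|\leq\nu(\lambda)$ at every zero of $\lambda$. Since $\tau_{\pm j}=\kappa^{\pm j}\tau_0$, we get $j=1$, and $\nu(\tau_0)=0\neq\nu(\tau_1)$ at every such zero. In particular $Q_+$ is not a parabola with parallel axis, so $\tau_1$ is a unit away from the zeros of $\lambda$. Hence $\tau_0$ has no zeros or poles, and is a constant $a$. By \eqref{eq_kappa}, the line $\ell_1$ then satisfies
\[ p=\frac{2\mu a(1+\tau^2)}{(\tau+a)^2}. \]
If $a=\pm i$, then $p$ is a constant multiple of $y^{\pm1}$, which describes a pencil. Otherwise $p$ has a double pole at a non-isotropic direction, whereas for the tangents of a conic such poles are simple. Both cases are contradictions.
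\end{proof}

\begin{lemma}\label{lem_confocal}
Let $W=T_{\mu_1}^{m_1}\cdots T_{\mu_k}^{m_k}$, with distinct $\mu_i$ and nonzero $m_i$. Let $\ell$ be a generic line, let $E=\C(\ell)(\sqrt{\lambda-\mu_1},\ldots,\sqrt{\lambda-\mu_k})$, and let $\sigma$ change the sign of the first square root. Let $g\in\C(\mc L)^*$ have support containing the tangent lines of some irreducible curve of degree at least $2$ outside the family. Let $g'$ be a possibly empty product of discriminants of conics outside the family. Then
\[ g(W\ell)\,g(\sigma(W\ell))\not\equiv g'(\ell)\quad\text{in }E. \]
\end{lemma}

\begin{proof}
Suppose the equivalence holds, and view it in $\K(A)$. Let $S\subset A(\K)$ be the set where $g\circ W$ has odd order. It is nonempty, since $\lambda$ is nonconstant on some curve in $\supp g$. Put $T=T_{\mu_1}^{2m_1}$, so that $\sigma(W\ell)=WT^{-1}\ell$. Then $g'$ has odd order exactly on the symmetric difference of $S$ and $TS$.

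As $T$ has infinite order, the two ends of $S$ along a $T$-orbit give two points of this symmetric difference that differ by a nonzero power of $T$. These points are non-isotropic: the isotropic points of $A$ are fixed by reversal of orientation, which preserves $g'$, so $g'$ has even order there. Both points are therefore lines tangent to conics outside the family. This contradicts Lemma \ref{lem_conic}.
\end{proof}

\section{Galois groups of trajectories}\label{sect_galois}

\subsection{Reduced trajectories}

\begin{defn}
A \emph{reduced trajectory} of length $n$ is a sequence of generic lines $\ell_0,\ldots,\ell_n$ in which step $j$, from $\ell_{j-1}$ to $\ell_j$, is of one of two kinds.
\begin{enumerate}
\item A \emph{simple step} is a reflection at a point $x_j$ of an irreducible curve $C_j$ of degree $d_j\geq3$. It is \emph{repeated} if step $j-1$ is a reflection in the same curve, and we then require $x_j\neq x_{j-1}$. Its \emph{degree} is $d_j-1$ if it is repeated and $d_j$ otherwise. Its \emph{discriminant} is $\delta_{C_j}$. We let $N_j$ be the Galois closure of $E_j/F_{j-1}$.
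\item A \emph{confocal step} is $\ell_j=W\ell_{j-1}$, with $W$ as in Lemma \ref{lem_confocal} and $k\geq1$. Its \emph{discriminants} are the nonempty products of distinct $\lambda-\mu_i$. We let $E_j=N_j$ be the field obtained by adjoining all the $\sqrt{\lambda-\mu_i}$ to $F_{j-1}$, or equivalently to $F_j$. Consecutive confocal steps must belong to different families.
\end{enumerate}
\end{defn}

Put $B_j=E_{j-1}$ if step $j$ is repeated, and $B_j=F_{j-1}$ otherwise. Then $\Gamma_j=\Gal(N_j/B_j)$ is a full symmetric group or $(\Z/2)^k$. Every quadratic subextension of $N_j/B_j$ is generated by $\sqrt{g(\ell_{j-1})}$ for a discriminant $g$ of the step. Every nontrivial quotient of $\Gamma_j$ has a quotient of order $2$. The only steps that are neither confocal nor of degree at least $3$ are repeated reflections in cubics.

A reduced trajectory read backwards is again reduced. We write $N_j'$ and $\Gamma_j'$ for the data of step $j$ read backwards. Finally, put $K_{a,b}=E_a\cdots E_b$ for $a\leq b$, and $K_{a+1,a}=F_a$.

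\begin{thm}\label{thm_galois}
For every reduced trajectory of length $n\geq1$,
\[ \Gal(K_{1,n-1}N_n/K_{1,n-1})=\Gamma_n. \]
In particular, $\ell_n$ is not defined over $F_0$.
\end{thm}

The last sentence follows from the first, because $\Gamma_n$ moves $\ell_n$. For a simple step, reflections at different points are different lines. For a confocal step, $T_{\mu_1}$ has infinite order.

We prove two stronger statements together. In the second, we also allow step $1$ to be \emph{trivial}, meaning that $\ell_0=\ell_1$ and $E_1=F_1$.

\begin{prop}\label{prop_ind}
Every reduced trajectory of length $n$ has the following properties.
\begin{itemize}
\item[$(\mathrm A_n)$] Let $n\geq2$, and if $n=2$ assume that step $2$ is not repeated. Then
\[ \Gal(K_{2,n-1}N_1'N_n/K_{2,n-1})=\Gamma_1'\times\Gamma_n. \]
\item[$(\mathrm B_n)$] Let $n\geq3$, and assume that step $1$ is trivial, confocal, or a reflection in a cubic. If $g$ is a discriminant of step $n$, then there is no $h\in E_1$ with $g(\ell_{n-1})\equiv h$ in $K_{1,n-1}$.
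\end{itemize}
\end{prop}

Statement $(\mathrm A_n)$ implies Theorem \ref{thm_galois} in length $n$; the cases that it omits hold by the definition of $\Gamma_n$.

\subsection{Setting up the induction}

If $(\mathrm A_2)$ failed, then $N_1'$ and $N_2$ would share a quadratic extension of $F_1$. But discriminants of the two steps have different supports. So $(\mathrm A_2)$ holds.

Let $n\geq3$, and assume Proposition \ref{prop_ind}, and hence Theorem \ref{thm_galois}, for all shorter trajectories. Then $K_{2,n-1}N_n$ and $K_{2,n-1}N_1'$ have groups $\Gamma_n$ and $\Gamma_1'$ over $K_{2,n-1}$. If $(\mathrm A_n)$ fails, they share a quadratic subextension. A discriminant of step $n$ is then equivalent in $K_{2,n-1}$ to an element of $F_1$. This contradicts $(\mathrm B_n)$ for the trajectory obtained by making step $1$ trivial.

So it remains to prove $(\mathrm B_n)$. Fix a trajectory as in that statement. The next two lemmas are proved under the induction hypothesis.

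\begin{lemma}[new squares]\label{lem_ker}
Let $k\leq n-1$, and let step $k$ be confocal or a reflection in a cubic. Suppose $c\in E_k^*$ is a square in $K_{1,k}$. Then $c\equiv g'(\ell_{k-1})$ in $E_k$, where $g'$ is $1$ or a discriminant of step $k-1$. In the latter case, step $k-1$ is confocal, or steps $k-1$ and $k$ are reflections in the same cubic.
\end{lemma}

\begin{proof}
Let $a$ be maximal such that $c$ is a square in $K_{a,k}$, and suppose $a<k$. Then $K_{a,k}/K_{a+1,k}$ has a quadratic subextension. Apply Theorem \ref{thm_galois} to steps $k,\ldots,a$, read backwards. It shows that step $a$, so read, is confocal or a repeated reflection in a cubic, and that $c\equiv g'(\ell_a)$ in $K_{a+1,k}$ for one of its discriminants $g'$. By $(\mathrm B_{k-a+1})$ for the same backward trajectory, $a=k-1$.
\end{proof}

\begin{lemma}[descent]\label{lem_descent}
Let $2\leq j\leq n-1$, and let step $j$ be simple of degree $e\geq3$. Put $K=K_{1,j-1}$. Let $B$ be $B_j$ or, if step $j-1$ is confocal, any field between $F_{j-1}$ and $E_{j-1}$. Suppose $u\in BE_j$ and $h\in K$ satisfy $u\equiv h$ in $KE_j$. Then there is $f\in B$ such that $f\equiv u$ in $BE_j$ and $f\equiv h$ in $K$.
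\end{lemma}

\begin{proof}
Put $N=BN_j$. By induction, $\Gal(KN/K)=\Gal(N/B)=S_e$. Let $u_1,\ldots,u_e$ be the conjugates of $u$, and let $V\subset N^*/N^{*2}$ be generated by the products $u_au_b$. Each $u_a$ is equivalent to $h$ in $KN$, so every class in $V$ becomes trivial in $KN$.

We claim that $V=0$. Consider the tower
\[ B\subset E_{j-1}\subset K_{j-2,j-1}\subset\cdots\subset K \]
and its compositum with $N$. A layer coming from a simple step of degree at least $3$ still has full symmetric Galois group after adjoining $N$, by $(\mathrm A_i)$ for $i<n$. It has no quadratic subextension, so it creates no new squares. Every other layer is generated by square roots of elements of $K$, and the classes of these elements are fixed by $S_e$. Filter $V$ according to the layer at which a class becomes trivial. Then $S_e$ acts trivially on each graded piece. So if $V\neq0$, it has a nonzero quotient with trivial action. In that quotient all the $u_au_b$ with $a\neq b$ have the same class. The product of $u_1u_2$, $u_2u_3$ and $u_1u_3$ is a square, so this class is trivial. This contradiction proves the claim.

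Write $G_M$ for the absolute Galois group of a field $M$. Let $\chi$ be the quadratic character of $G_{BE_j}$ defined by $u$, and $\psi$ that of $G_K$ defined by $h$. They agree on $G_{KE_j}$. We have $G_B=G_KG_N$, and $\chi|_{G_N}$ is invariant under conjugation by $G_B$ because $V=0$. Hence
\[ \gamma\gamma'\mapsto\psi(\gamma)\chi(\gamma')\qquad(\gamma\in G_K,\ \gamma'\in G_N) \]
is a well-defined quadratic character of $G_B$. It restricts to $\psi$ on $G_K$, and to $\chi$ on $G_{BE_j}=G_{KE_j}G_N$. Let $f$ be the corresponding element of $B$.
\end{proof}

\subsection{The inductive step}

\begin{proof}[Proof of $(\mathrm B_n)$]
Suppose $g(\ell_{n-1})\equiv h$ in $K_{1,n-1}$, with $h\in E_1$. Note that $\supp g\neq\varnothing$. There are three cases.

\emph{Case 1: step $n-1$ is confocal.} Let $\sigma\in\Gamma_{n-1}$ change the sign of one square root. It extends to an automorphism of $K_{1,n-1}$ over $K_{1,n-2}$, which fixes $h$. So the element $g(\ell_{n-1})g(\sigma\ell_{n-1})$ of $E_{n-1}$ is a square in $K_{1,n-1}$. By Lemma \ref{lem_ker}, it is equivalent in $E_{n-1}$ to $g'(\ell_{n-2})$, where $g'$ is $1$ or a discriminant of a confocal step $n-2$. Neither step $n-2$ nor step $n$ uses the family of step $n-1$. This contradicts Lemma \ref{lem_confocal}.

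\emph{Case 2: step $n-1$ is simple of degree at least $3$.} Let $a,\ldots,n-1$ be the maximal run of reflections in the curve $C_{n-1}$. If this curve is a cubic, then $a=n-1$. Otherwise $a\geq2$ by the assumption on step $1$. In both cases $a\geq2$, and all steps in the run have degree at least $3$. Start from $u_{n-1}=g(\ell_{n-1})$, and apply Lemma \ref{lem_descent} for $j=n-1,\ldots,a$ with $B=B_j$. We obtain elements $u_j\in E_j$ with $u_j\equiv u_{j+1}$ in $E_jE_{j+1}$, such that $u_a$ is equivalent in $E_a$ to an element of $F_{a-1}$. By Lemma \ref{lem_run}, $\supp g=\varnothing$, a contradiction.

\emph{Case 3: steps $n-2$ and $n-1$ are reflections in the same cubic $C$.} Now $K_{1,n-1}$ is the quadratic extension of $K_{1,n-2}$ given by $\sqrt{\delta_C(\ell_{n-2})}$. The norm of $u=g(\ell_{n-1})$ is
\[ c=g^\sharp(\ell_{n-2})/g(\ell_{n-3})\in E_{n-2}. \]
It is a square in $K_{1,n-2}$, since $u\equiv h$. Lemma \ref{lem_ker} gives $c\equiv g'(\ell_{n-3})$ in $E_{n-2}$, that is,
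\[ (gg')(\ell_{n-3})\equiv g^\sharp(\ell_{n-2})\quad\text{in }E_{n-2}. \]
By Lemma \ref{lem_run} with $k=1$, we have $\supp g'=\supp g$ and $\supp g^\sharp=\varnothing$. In particular $g'\neq1$, so $n\geq4$, and step $n-3$ is confocal or is a reflection in $C$. The second possibility means that $g'=\delta_C$, which contradicts Lemma \ref{lem_flex}.

So step $n-3$ is confocal, and step $n-2$ has degree $3$. Put $B=F_{n-3}(\sqrt{g'(\ell_{n-3})})\subset E_{n-3}$. Then $c=c_0^2$ with $c_0\in BE_{n-2}$. The identity
\[ u\,(\Tr u+2c_0)=(u+c_0)^2, \]
with the sign of $c_0$ chosen so that $\Tr u+2c_0\neq0$, shows that $u$ is equivalent in $BE_{n-2}E_{n-1}$ to some $u'\in BE_{n-2}$. Then $u'h$ is a square in $K_{1,n-1}$. After multiplying $u'$ by $\delta_C(\ell_{n-2})$ if necessary, it is a square in $K_{1,n-2}$. Lemma \ref{lem_descent} with $j=n-2$ now gives $f\in B$ with $g(\ell_{n-1})\equiv f$ in $BE_{n-2}E_{n-1}$.

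By Theorem \ref{thm_galois} for steps $n-1,n-2,n-3$ read backwards, $g'(\ell_{n-3})$ is not a square in $E_{n-2}E_{n-1}$. So Lemma \ref{lem_cubic} applies and gives $\supp g=\varnothing$, a contradiction.
\end{proof}

This completes the proof of Proposition \ref{prop_ind} and of Theorem \ref{thm_galois}.

\section{Periodic orbits}\label{sect_periodic}

\begin{proof}[Proof of Theorem \ref{thm_ivrii} (1)]
Let $d\geq3$. A generic point of $C\times D$ and an orbit of length $n$ starting from it determine a reduced trajectory with $n+1$ simple steps. By Theorem \ref{thm_galois}, all $(d-1)^n$ orbits with this starting point are conjugate, so the graph of $b^n$ is irreducible. By the last assertion of that theorem, applied to the final $n$ steps, the graph is not the diagonal.

If $d=2$, then $b$ is birational and fixes the general unit vector tangent to $C$. In terms of arclength $t$ and the angle $\phi$ to the tangent, $b(t,\phi)=(t+2\phi/k,\phi)+O(\phi^2)$, where $k\neq0$ is the curvature. So $b$ has infinite order.
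\end{proof}

For real billiards, we must check that a physical trajectory gives a reduced one. Consider a family of real rays, indexed by an open set of incoming lines $\ell_0$, that reflect transversally in a fixed sequence of real algebraic arcs. We assume that consecutive reflection points are distinct, and that the ray travels forward from each to the next. After shrinking the open set, all the points and lines are analytic functions of $\ell_0$, algebraic over $F_0=\C(\ell_0)$.

\begin{lemma}\label{lem_length}
If there is at least one reflection and the arcs lie on conics of one confocal family, then the composite of the reflections is not the identity on oriented lines.
\end{lemma}

\begin{proof}
Suppose it is. Let $x_1,\ldots,x_k$ be the reflection points and $\mathbf v_0,\ldots,\mathbf v_k$ the unit directions, so that $\mathbf v_k=\mathbf v_0$, $k\geq2$, and $x_k$ lies on $\ell_0$. Put
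\[ \varepsilon=\sum_{i=1}^{k-1}|x_{i+1}-x_i|-\langle x_k-x_1,\mathbf v_0\rangle=\sum_{i=1}^k\langle x_i,\mathbf v_{i-1}-\mathbf v_i\rangle . \]
Since $\mathbf v_1\neq\mathbf v_0$, we have $\varepsilon>0$. The reflection law says that $\langle dx_i,\mathbf v_{i-1}-\mathbf v_i\rangle=0$, so
\[ d\varepsilon=\sum_{i=1}^{k-1}\langle x_{i+1}-x_i,d\mathbf v_i\rangle+\langle x_1-x_k,d\mathbf v_0\rangle=0 . \]
Here each term vanishes because a unit vector is orthogonal to its differential. Thus $\varepsilon$ is a positive constant.

All the $x_i$ and $\mathbf v_i$ are defined over the field generated over $F_0$ by the $\sqrt{\lambda-\mu}$, where $C_\mu$ ranges over the mirrors. The classes $\lambda-\mu$ are independent modulo squares, and are unchanged by reversal of orientation. So this field has an automorphism over $\C$ that reverses $\ell_0$ and negates every $\sqrt{\lambda-\mu}$. By the quadratic formula and induction on $i$, it fixes each $x_i$ and negates each $\mathbf v_i$. Hence $\varepsilon=-\varepsilon$, a contradiction.
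\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ivrii} (2)]
For each $n$, the set of $n$-periodic points is semialgebraic. If it has positive measure, then it contains an open set. We obtain a family of rays as above, whose outgoing line is equal to its incoming line $\ell_0$. Each arc lies on a real curve that is irreducible over $\C$.

Unfold the straight mirrors: at each one, reflect the rest of the trajectory and all later mirrors across it. This produces a family of rays that reflect only in real curves of degree at least $2$. Consecutive reflection points are still distinct, and the outgoing line is $\varphi(\ell_0)$ for a fixed isometry $\varphi$.

Suppose first that no mirrors remain. Then $\varphi$ fixes an open set of lines, so it is the identity. But $\varphi$ moves the starting point along $\ell_0$ by the length of the periodic orbit, a contradiction.

Otherwise, divide the reflections in conics into maximal consecutive blocks belonging to a single confocal family. The composite of a block has the form $\prod T_\mu^{m_\mu}$, and by Lemma \ref{lem_length} not all the $m_\mu$ are zero. So each block is a confocal step. The other reflections are simple steps. We have constructed a reduced trajectory of positive length whose last line $\varphi(\ell_0)$ is defined over $F_0$. This contradicts Theorem \ref{thm_galois}.

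Thus the $n$-periodic points have measure $0$ for every $n$, and so does their union.
\end{proof}

\end{document}
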